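\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{R}/\mathbb{Z}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\bpi}{\boldsymbol{\pi}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\disc}{disc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The rate of growth in the Erd\H{o}s discrepancy problem}
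\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that any sequence $f(1),\dots,f(N)$ of signs, or of unit vectors in a Hilbert space, satisfies
$$\max_{nd\le N}\Big\|\sum_{j=1}^n f(jd)\Big\|\gg\sqrt{\log\log N}.$$
The proof has three steps. We attach a spectral measure to $f$, use the decoupling inequality of Pilatte and Tao--Ter\"av\"ainen to show that this measure is nearly symmetric on the rationals, and then show that mass at one denominator forces mass at many larger ones.

In the other direction, we show that the conjectured rates $\log N$ (for signs) and $\sqrt{\log N}$ (for vectors) are both false if gaps between primes in reduced classes modulo $15$ are $N^{o(1)}$. If these gaps are polylogarithmic, there are unit vectors with discrepancy $O((\log N\log\log N)^{1/4})$.
\end{abstract}

\section{Introduction}

Let $f$ be a function with values in a real or complex Hilbert space $H$, defined at least on $\{1,\dots,N\}$. Its \emph{discrepancy up to $N$} is
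$$\disc_N(f):=\max_{n,d\in\N:\ nd\le N}\Big\|\sum_{j=1}^n f(jd)\Big\|.$$
Answering a question of Erd\H{o}s \cite{erdos}, Tao \cite{tao} proved that $\disc_N(f)\to\infty$ for every infinite sequence of unit vectors. Our main result supplies a rate.

\begin{theorem}[Quantitative discrepancy, vector-valued case]\label{main}
There is an absolute constant $c>0$ with the following property. If $N\ge3$ and $f\colon\{1,\dots,N\}\to H$ satisfies $\|f(n)\|\ge1$ for all $n$, then
$$\disc_N(f)\ge c\sqrt{\log\log N}.$$
\end{theorem}

\begin{corollary}[Quantitative discrepancy for signs]
A finite sequence with values in $\{-1,+1\}$ and discrepancy at most $C$ has length at most $\exp\exp(O(C^2))$.
\end{corollary}

The best earlier bound that we know of is due to McNamara \cite{mcnamara}. He obtained a sum of size $(\log\log N)^{1/484-o(1)}$ with $n\le N$ and $d\le e^N$. In terms of $\disc_N$, this is a bound of $(\log\log\log N)^{1/484-o(1)}$. Theorem \ref{main} removes a logarithm and raises the exponent to $1/2$.

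Two examples indicate how much more could be true.

\begin{example}[Modified characters]\label{bcc}
This example is from \cite{bcc} and \cite[Examples 1.4--1.6]{tao}. Let $\chi$ be a non-principal character to a fixed prime modulus $q$. Its partial sums $S_\chi(x):=\sum_{n\le x}\chi(n)$ are bounded. Given $|z|=1$, let $\psi$ be the completely multiplicative function with $\psi(q)=z$ and $\psi(p)=\chi(p)$ for $p\ne q$. Sorting $n$ by the power of $q$ dividing it gives, for every $k$,
\begin{equation}\label{layers}
\sum_{n\le x}\psi(n)=\sum_{0\le j<k}z^jS_\chi(x/q^j)+\sum_{n\le x:\ q^k|n}\psi(n).
\end{equation}
For $q=3$ and $z=-1$ we get signs with $\disc_N(\psi)\le(\frac12+o(1))\frac{\log N}{\log 3}$. If instead we regard $\psi(n)$ as an $L^2$ function of $z$, the terms $z^j$ are orthogonal, and we get unit vectors with discrepancy $O(\sqrt{\log N})$.
\end{example}

\begin{example}[Mixing many moduli]\label{mix}
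Let $N$ be large, put $K:=3\log N/\log\log N$, and let $p$ range over the odd primes up to $K$. Set $a_p:=\lceil K/p\rceil$, $c_p:=(\log p)/p$ and $\Sigma:=\sum_pc_p=(1+o(1))\log\log N$. The vector $\phi_p(m):=(p-2)^{-1/2}(\chi(m))_{\chi\ne\chi_0}$, indexed by the non-principal characters modulo $p$, has norm $1_{p\nmid m}$. By orthogonality of characters, $\|\sum_{m\le x}\phi_p(dm)\|^2\ll p$. Consider the orthogonal sum
$$f(n):=\bigoplus_p\ \bigoplus_{0\le a<a_p}(2c_p/\Sigma)^{1/2}\,1_{p^a|n}\,\phi_p(n/p^a).$$
Then $\disc_N(f)^2\ll\Sigma^{-1}\sum_pc_pa_pp\ll K$. For $n\le N$, the primes with $p^{a_p}|n$ satisfy $\sum c_p\le K^{-1}\sum a_p\log p\le(\log N)/K\le\Sigma/2$. Hence $1\le\|f(n)\|^2\le2$, while
$$\disc_N(f)\ll\sqrt{\log N/\log\log N}.$$
So Theorem \ref{main}, as stated, cannot hold with $\sqrt{\log N}$. Note that the vectors here do not have norm exactly $1$.
\end{example}

It has been expected that Example \ref{bcc} has the least possible order of growth. Erd\H{o}s conjectured that $\disc_N(f)\gg\log N$ for signs (see \cite[Problem 67]{bloom}), and Tao \cite[\S1]{tao} conjectured that $\sqrt{\log N}$ is the correct order for unit vectors. Our next results show that both conjectures conflict with the expected distribution of the primes.

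Let $G(N)$ be the least integer $G\ge\log N$ such that every interval $(x,x+G]$ with $0\le x\le N$ contains a prime from each reduced class modulo $15$. Cram\'er's model predicts that $G(N)\le(\log N)^{O(1)}$.

\begin{theorem}[Unit vectors of small discrepancy]\label{upper}
For each $N\ge3$ there is a function $f$ from $\N$ to the unit sphere of a finite-dimensional Hilbert space such that
$$\sup_{n\le N,\ d\in\N}\Big\|\sum_{j=1}^nf(jd)\Big\|\ll(\log N\log G(N))^{1/4}.$$
\end{theorem}

Call $\theta\in(0,1)$ \emph{admissible} if, as $x\to\infty$, the interval $(x,x+x^\theta]$ contains $x^{\theta-o(1)}$ primes from each of the classes $\pm1\ (3)$. Every $\theta>7/12$ is admissible, by Huxley's prime number theorem for short intervals in its version for a fixed modulus \cite{huxley,rama}. If $G(N)=N^{o(1)}$, then every $\theta$ is admissible.

\begin{theorem}[Signs of small discrepancy]\label{signs}
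Let $\theta$ be admissible. For each $N$ there is a completely multiplicative $g\colon\N\to\{-1,+1\}$ with
$$\max_{n\le N}\Big|\sum_{j=1}^ng(j)\Big|\le\Big(\frac\theta2+o(1)\Big)\frac{\log N}{\log3}\qquad(N\to\infty).$$
In particular, the constant $\frac12$ in Example \ref{bcc} can unconditionally be lowered to $\frac7{24}$, if the function is allowed to depend on $N$.
\end{theorem}

\begin{corollary}[Conditional failure of the conjectured rates]\label{fail}
If $G(N)=N^{o(1)}$, then there is an infinite sequence of signs with $\disc_N=o(\log N)$, and an infinite sequence of unit vectors with $\disc_N=o(\sqrt{\log N})$. If $G(N)\le(\log N)^{O(1)}$, then there is an infinite sequence of unit vectors with $\disc_N\ll(\log N\log\log N)^{1/4}$ for all $N\ge3$.
\end{corollary}

Thus a proof of either conjecture would produce gaps of polynomial size between primes in a fixed progression. We have not been able to disprove the conjectures unconditionally, nor to determine the true rate.

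We now describe the proof of Theorem \ref{main}. Tao's argument passes to random completely multiplicative functions, using a reduction from the {\tt Polymath5} project \cite{polymath}, and then separates pretentious from non-pretentious functions. We keep the idea of averaging over dilations, but afterwards we work only with a measure on the circle. For $q\in\N$, let $\nu_q$ be the uniform probability measure on $\{a/q:(a,q)=1\}\subset\T$.

\begin{definition}\label{def}
Let $B\ge2$ be an integer and let $D\ge1$. A probability measure $\sigma$ on $\T$ is a \emph{$(B,D)$-measure} if the following hold, with absolute implied constants.
\begin{itemize}
\item[(i)] (Small sums) For $n\le B^{300}$ we have $\int|\sum_{j=1}^ne(j\alpha)|^2\,d\sigma(\alpha)\le5D^2$.
\item[(ii)] (Dilation) If $p\le B^{300}$ is prime and $P(\alpha)=\sum_{1\le j\le B^{300}}a_je(j\alpha)$ with $\sum_j|a_j|\le1$, then
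$$\int|P(p\alpha)|^2\,d\sigma(\alpha)\ge\frac1p\int|P(\alpha)|^2\,d\sigma(\alpha)-O(B^{-300}).$$
\item[(iii)] (Symmetry) There are real numbers $m_q$ with $\sum_q|m_q|\le B$ such that
$$\hat\sigma(h)=\sum_qm_q\hat\nu_q(h)+O(B^{-300})\qquad(1\le|h|\le B^{300}).$$
\end{itemize}
\end{definition}

\begin{proposition}[Existence of a spectral measure]\label{exist}
Let $N$ be large, let $f$ be as in Theorem \ref{main}, and suppose that $D:=\disc_N(f)\le\sqrt{\log\log N}$. Then a $(B,D)$-measure exists for some $B$ with $\log B\gg\log\log N$.
\end{proposition}

\begin{proposition}[Growth of the spectrum]\label{growth}
If $B$ is large and a $(B,D)$-measure exists, then $D^2\gg\log B$.
\end{proposition}

These two propositions give Theorem \ref{main} for large $N$. For bounded $N$ it follows from $\disc_N(f)\ge1$.

Property (iii) is a quantitative relative of the results of Frantzikinakis--Host \cite{fh} and Tao--Ter\"av\"ainen \cite{tt-structure} on the absence of irrational spectrum. Frantzikinakis \cite{frantz} has applied such results to weighted discrepancy. We derive (iii) from the following theorem. It is Tao and Ter\"av\"ainen's extension of an inequality of Pilatte \cite{pilatte}, which in turn builds on work of Helfgott and Radziwi\l\l{} \cite{hr}.

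\begin{theorem}[Decoupling inequality]\label{decouple}
\cite[Theorem 3.3]{tt} (see also \cite[\S2.3]{guo}). Let $\eps>0$ be a sufficiently small constant and let $R$ be large in terms of $\eps$. Put $J:=\lfloor\eps^2\log R\rfloor$ and $\rho:=R^{\eps/(2J)}$. For $1\le i\le J$, let $\mathcal P_i$ be the set of primes with
$$\rho^{2i-2}<\frac{\log p}{R^{1-\eps}}<\rho^{2i-1}.$$
Put $V_i:=\sum_{p\in\mathcal P_i}1/p$ and $V:=\max_iV_i$. Then for any interval $I$ of at least $\exp(R^{2.01})$ integers, any residue classes $b_p\ (p)$, and any $g_1,g_2\colon\Z\to\C$ bounded by $1$,
$$\sum_{p_1\in\mathcal P_1,\dots,p_J\in\mathcal P_J}\bigg|\sum_{n\in I}g_1(n)g_2(n+p_1\cdots p_J)\prod_{i=1}^J\Big(1_{n=b_{p_i}\ (p_i)}-\frac1{p_i}\Big)\bigg|\ll_\eps V^{0.51J}|I|.$$
\end{theorem}

No multiplicativity is assumed here, which is why we can work inside $\{1,\dots,N\}$. Proposition \ref{exist} is proved in Sections \ref{fourier-sec} and \ref{decouple-sec}, and Proposition \ref{growth} in Section \ref{bcc-sec}. The constructions are in Section \ref{small-sec}, which is independent of the other sections.

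\begin{remark}
Stronger estimates for two-point correlations of the Liouville and M\"obius functions have recently appeared \cite{openai,lichtman}. In our argument, however, improving the saving from one power of $\log N$ to another would affect only the constant $c$. We use the Siegel--Walfisz theorem and do not claim that $c$ is effective.
\end{remark}

\subsection{Notation}

We write $X\ll Y$ or $X=O(Y)$ if $|X|\le CY$ for a constant $C$, and we indicate by subscripts the parameters on which $C$ may depend. We put $e(\alpha):=e^{2\pi i\alpha}$ and $\hat\sigma(h):=\int e(h\alpha)\,d\sigma(\alpha)$. The letter $p$ denotes a prime, and $\mu,\varphi,\tau$ are the M\"obius, Euler and divisor functions. Random variables are usually set in boldface. Hilbert spaces are complexified if necessary, and inner products are linear in the first variable.

\section{Reduction to a spectral measure}\label{fourier-sec}

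Let $N,f,D$ be as in Proposition \ref{exist}, and extend $f$ by zero to $\Z$. Fix an absolute constant $\eps$ small enough that Theorem \ref{decouple} applies, $(3\eps)^{-0.49}\ge2^{301}$, and $604\eps^2\le1$. We use the notation of that theorem with
$$R:=(\log N)^{1/3},\qquad B:=2^J.$$
By Mertens' theorem, $V_i=\log\rho+O(R^{-1/2})$. Hence $V_1\cdots V_J\gg V^J$ and $V\ge1/(3\eps)$. The sets $\mathcal P_i$ are disjoint, and $p_1\cdots p_J<e^R$ whenever $p_i\in\mathcal P_i$. For large $N$ we also have
\begin{equation}\label{sizes}
\log B\gg\log\log N,\qquad D^2\le B,\qquad B^{302}\le R^{1/2},\qquad V^{-0.49J}\le B^{-301}.
\end{equation}

We introduce some independent random variables. Let $X$ be the largest power of two not exceeding $N^{1/4}$. Let $\n$ be a random integer in $(X,X^2]$ whose law $w(n)$ is proportional to $1/n$. For $1\le i\le J$, let $\p_i,\p_{i,1},\p_{i,2},\dots$ be random elements of $\mathcal P_i$, each taking the value $p$ with probability $1/(pV_i)$. Finally let
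$$\dd:=\prod_{p\le R^{1/2}}p^{\mathbf a_p}\prod_{i=1}^J\prod_{l=1}^{\mathbf k_i}\p_{i,l},$$
where the $\mathbf a_p$ and $\mathbf k_i$ are uniform on $\{1,\dots,\lceil R\rceil\}$. Then $\log\dd\ll R^2=(\log N)^{2/3}$, so $\dd(\n+j)$ lies in $[1,N]$ whenever $|j|\le X^{1/2}$.

These variables have two approximate invariances. First, increasing one of the $\mathbf a_p$ or $\mathbf k_i$ by one changes its law by $O(1/R)$ in total variation. Write $\bpi_S:=\prod_{i\in S}\p_i$ for $S\subset\{1,\dots,J\}$. It follows that
\begin{equation}\label{folner}
\text{$p\dd$ (for $p\le R^{1/2}$) and $\bpi_S\dd$ have laws within $O(J/R)$ of that of $\dd$.}
\end{equation}
Second, for $m\le e^R$ and bounded $\Phi$, substituting $n=mn'$ gives
\begin{equation}\label{scale}
\E\,m1_{m|\n}\Phi(\n)=\E\,\Phi(m\n)+O(R^{-2}\sup|\Phi|),
\end{equation}
because the ranges $(X/m,X^2/m]$ and $(X,X^2]$ differ by a set of harmonic mass $O(R)$.

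Since $\E\|f(\dd\n)\|^2\ge1$, we may divide $f$ by a constant at least $1$ so that
$$\E\|f(\dd\n)\|^2=1.$$
We still have $\disc_N(f)\le D$. In particular $\|f(n)\|^2\le D^2\le B$ for all $n$. Define
$$d\sigma(\alpha):=\E\Big\|\sum_n\sqrt{w(n)}\,f(\dd n)e(-n\alpha)\Big\|^2d\alpha.$$
By Parseval's identity this is a probability measure. For $|j|,|j'|\le X^{1/2}$ we have
$$\sum_n\big|\sqrt{w(n+j)w(n+j')}-w(n)\big|\ll X^{-1/2},$$
and therefore
\begin{equation}\label{corr}
\hat\sigma(j-j')=\E\big\langle f(\dd(\n+j)),f(\dd(\n+j'))\big\rangle+O(BX^{-1/2}).
\end{equation}

We now check the first two properties in Definition \ref{def}. By \eqref{corr}, the integral in (i) equals $\E\|\sum_{j=1}^nf(\dd(\n+j))\|^2+o(1)$. The inner sum is the difference of two sums along homogeneous progressions, so its norm is at most $2D$. This proves (i).

For (ii), we use \eqref{corr}, discard the event $p\nmid\n$ by positivity, and apply \eqref{scale}:
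\begin{align*}
\int|P(p\alpha)|^2\,d\sigma&\ge\frac1p\,\E\,p1_{p|\n}\Big\|\sum_ja_jf(\dd(\n+pj))\Big\|^2-O(BX^{-1/2})\\
&\ge\frac1p\,\E\Big\|\sum_ja_jf(p\dd(\n+j))\Big\|^2-O(BR^{-2}).
\end{align*}
By \eqref{folner} and \eqref{corr}, the last expectation is $\int|P|^2\,d\sigma+O(BJ/R)$. All the errors are $O(B^{-300})$ by \eqref{sizes}, and (ii) follows.

\begin{remark}
The lower bound on $\|f(n)\|$ is used only through $\E\|f(\dd\n)\|^2\ge1$. By homogeneity, the proof therefore gives
$$\disc_N(f)^2\gg(\log\log N)\,\E\|f(\dd\n)\|^2$$
for \emph{every} $f$, once $N$ is large. The law of $\dd\n$ is thus a finite version of the system of weights asked for in \cite[Problem 3.9]{gowers}.
\end{remark}

\section{Applying the decoupling inequality}\label{decouple-sec}

We now prove property (iii), which completes the proof of Proposition \ref{exist}. By conjugation we may assume $1\le h\le B^{300}$. Write $\bpi:=\p_1\cdots\p_J$ and consider the centred correlation
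$$\Delta(h):=\E\,\big\langle f(\dd(\n+h\bpi)),f(\dd\n)\big\rangle\prod_{i=1}^J(\p_i1_{\p_i|\n}-1).$$

We first show that $\Delta(h)$ is small. Condition on $\dd$, and split $(X,X^2]$ into dyadic intervals $(Y,2Y]$. For any scalar functions $s,t$ bounded by $1$, we claim that
\begin{equation}\label{scalar}
\sum_{p_1,\dots,p_J}\ \sum_{Y<n\le2Y}\frac Yn\,s(n)\,t(n+hp_1\cdots p_J)\prod_{i=1}^J\Big(1_{p_i|n}-\frac1{p_i}\Big)\ll V^{0.51J}Y.
\end{equation}
To see this, write $n=hn'+b$ with $0\le b<h$. Every $p_i$ exceeds $h$, so $p_i|n$ is a congruence condition on $n'$ modulo $p_i$. The shift by $hp_1\cdots p_J$ becomes a shift of $n'$ by $p_1\cdots p_J$. For each $b$, the variable $n'$ runs over an interval of length $Y/h+O(1)\ge\exp(R^{2.01})$. Applying Theorem \ref{decouple} and summing over $b$ gives \eqref{scalar}.

Grothendieck's inequality \cite{pisier} states that, for any finite matrix $(a_{mn})$ and vectors $u_m,v_n$ in the unit ball of a Hilbert space,
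$$\Big|\sum_{m,n}a_{mn}\langle u_m,v_n\rangle\Big|\ll\sup_{|s_m|,|t_n|\le1}\Big|\sum_{m,n}a_{mn}s_mt_n\Big|.$$
So \eqref{scalar} also holds with inner products of such vectors in place of the products of scalars. We sum over the dyadic intervals, and recall the laws of $\n$ and $\p_i$ and the bound $\|f\|^2\le B$. This yields
\begin{equation}\label{small}
\Delta(h)\ll\frac{BV^{0.51J}}{V_1\cdots V_J}\ll B^{-300}.
\end{equation}

Next we expand the product, as in \cite{pilatte}. Writing $S^c$ for the complement of $S$, we have
$$\prod_{i=1}^J(\p_i1_{\p_i|\n}-1)=\sum_{S\subset\{1,\dots,J\}}(-1)^{|S|}\bpi_{S^c}1_{\bpi_{S^c}|\n}.$$
By \eqref{scale}, the term $S$ contributes to $\Delta(h)$ the amount
$$(-1)^{|S|}\,\E\big\langle f(\bpi_{S^c}\dd(\n+h\bpi_S)),f(\bpi_{S^c}\dd\n)\big\rangle+O(BR^{-2}).$$
The variable $\bpi_{S^c}\dd$ is independent of $\n$ and $\bpi_S$, so \eqref{folner} lets us replace it by $\dd$. By \eqref{corr}, the contribution is then $(-1)^{|S|}\E\hat\sigma(h\bpi_S)+O(BJ/R)$. There are $B$ sets $S$. Isolating $S=\emptyset$ and using \eqref{small} and \eqref{sizes}, we obtain
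\begin{equation}\label{expand}
\hat\sigma(h)=\sum_{S\ne\emptyset}(-1)^{|S|+1}\,\E\hat\sigma(h\bpi_S)+O(B^{-300}).
\end{equation}

Each term on the right contains an average over primes, which we evaluate by the circle method.

\begin{lemma}\label{circle}
For each $i$ there are Borel functions $q_i\colon\T\to\N$ and $\omega_i\colon\T\to[0,1]$ such that
$$\E\,e(h\p_i\alpha)=\omega_i(\alpha)\,\hat\nu_{q_i(\alpha)}(h)+O(R^{-1/2})$$
for all $\alpha\in\T$ and $1\le h\le R$.
\end{lemma}

\begin{proof}
Put $T:=R^{12}$ and $x_0:=\exp(R^{1-\eps})$, so that $x_0<\p_i<e^R$. For $x_0\le x\le e^R$, call $\beta$ \emph{minor at scale $x$} if it is at distance more than $T/x$ from every rational of denominator at most $T$. In that case Dirichlet's theorem gives a reduced fraction $a/q$ with $T<q\le x/T$ and $|\beta-a/q|\le q^{-2}$. Vinogradov's estimate \cite[Chapter 25]{davenport} for the von Mangoldt function is
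$$\sum_{n\le y}\Lambda(n)e(n\beta)\ll\big(yq^{-1/2}+y^{4/5}+(yq)^{1/2}\big)\log^4y.$$
By partial summation it gives
\begin{equation}\label{minor}
\sum_{p\in I}\frac{e(p\beta)}p\ll R^{-2}\qquad\text{for every interval }I\subset[x,2x].
\end{equation}

If $h\alpha$ is not minor at scale $x$, then $\alpha$ is within $T/x$ of a rational of denominator at most $T^2$. At most one such rational lies within $T/x_0$ of $\alpha$. If there is none, then \eqref{minor} applies to $h\alpha$ at all of the $O(R)$ dyadic scales, and we take $\omega_i(\alpha):=0$ and $q_i(\alpha):=1$.

Otherwise let $a/q$ be this rational, in lowest terms, and let $\eta$ be its distance from $\alpha$. Then $h\alpha$ is minor at every scale $x$ with $x\eta>T$. Hence the primes with $p\eta>T$ contribute $O(1/R)$. By Mertens' theorem, the event $1/T<\p_i\eta\le T$ has probability $O(R^{\eps-1}\log T)=O(R^{-1/2})$. For the remaining primes, $e(hp\alpha)=e(hap/q)+O(R/T)$. Since $q\le(\log x_0)^{48}$, the Siegel--Walfisz theorem shows that these primes contribute
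$$\P(\p_i\eta\le1/T)\,\hat\nu_q(h)+O(1/R).$$
We take $q_i(\alpha):=q$ and $\omega_i(\alpha):=\P(\p_i\eta\le1/T)$.
\end{proof}

Given a non-empty $S$, choose $i\in S$. Let $\sigma_S$ be the law of $\bpi_{S\setminus\{i\}}\boldsymbol\alpha$, where $\boldsymbol\alpha$ is independent of everything else and has law $\sigma$. By the lemma,
$$\E\hat\sigma(h\bpi_S)=\int\E\,e(h\p_i\alpha)\,d\sigma_S(\alpha)=\sum_qm_{q,S}\,\hat\nu_q(h)+O(R^{-1/2}).$$
Here the numbers $m_{q,S}:=\int_{q_i(\alpha)=q}\omega_i\,d\sigma_S$ are non-negative, do not depend on $h$, and have sum at most $1$. Substituting into \eqref{expand} gives (iii) with $m_q:=\sum_{S\ne\emptyset}(-1)^{|S|+1}m_{q,S}$.

\section{A spectral Borwein--Choi--Coons analysis}\label{bcc-sec}

We now prove Proposition \ref{growth}. The model to keep in mind is Example \ref{bcc} with $q=3$. There the spectrum has mass about $3^{-k}$ at denominator $3^k$, and each such denominator adds a constant to the mean square of the partial sums. We shall see that (ii) forces the same pattern in general.

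We may assume that $D^2\le\log B$. Put
$$Q:=B^{12},\qquad L:=B^{200}.$$
Let $\nu_\infty$ be Lebesgue measure and put $m_\infty:=1-\sum_qm_q$. Below, $r$ ranges over $\N\cup\{\infty\}$, so that $\sum_rm_r=1$ and $\sum_r|m_r|\ll B$. By (iii), any trigonometric polynomial $W(\alpha)=\sum_hw_he(h\alpha)$ of degree at most $B^{300}$ satisfies
\begin{equation}\label{model}
\int W\,d\sigma=\sum_rm_r\int W\,d\nu_r+O\Big(B^{-300}\sum_h|w_h|\Big).
\end{equation}
The standard formula for Ramanujan sums gives $|\hat\nu_r(h)|\le(r,h)/\varphi(r)$ for finite $r$. Hence
\begin{equation}\label{ram}
\sum_{0<|h|\le n}|\hat\nu_r(h)|\le\frac{2n\tau(r)}{\varphi(r)}\ll nr^{-1/2}.
\end{equation}
For $r=\infty$ the left side vanishes.

\medskip\noindent\emph{Step 1: the masses at small denominators.}
For $q\le Q$ define
$$K_q(\alpha):=\Big|\frac1L\sum_{j=1}^Le\big(j(\alpha-1/q)\big)\Big|^2,\qquad M_q:=\varphi(q)\int K_q\,d\sigma\ge0.$$
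The Fourier coefficients of $K_q$ have magnitude at most $1/L$, and their magnitudes sum to $1$. We claim that
\begin{equation}\label{filter}
\int K_q\,d\nu_r=\frac{1_{r=q}}{\varphi(q)}+O(B^{-50}).
\end{equation}
For $r>B^{100}$ this follows from \eqref{ram}. For $r\le B^{100}$, every point of the support of $\nu_r$ other than $1/q$ is at distance at least $1/(qr)$ from $1/q$. At such a point $K_q\le(qr/L)^2$, while $K_q(1/q)=1$. This proves \eqref{filter}, and \eqref{model} now gives
\begin{equation}\label{mass}
M_q=m_q+O(B^{-37})\qquad(q\le Q).
\end{equation}

Suppose that $p|q$ and $pq\le Q$. Multiplication by $p$ preserves $\nu_\infty$ and sends $\nu_r$ to $\nu_{r/(r,p)}$ for finite $r$. Because $p|q$, we have $r/(r,p)=q$ only for $r=pq$. So \eqref{model} and \eqref{filter} give
$$\varphi(q)\int K_q(p\alpha)\,d\sigma(\alpha)=m_{pq}+O(B^{-37}).$$
By (ii) and \eqref{mass} we deduce that $M_{pq}\ge M_q/p-O(B^{-37})$, and hence
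\begin{equation}\label{chain}
pq\,M_{pq}\ge q\,M_q-O(B^{-25})\qquad(p|q,\ pq\le Q).
\end{equation}

\medskip\noindent\emph{Step 2: small denominators carry most of the mass.}
Apply \eqref{model} to $F(\alpha):=|\sum_{j=1}^Be(j\alpha)|^2$. For $r>B^6$, the bound \eqref{ram} gives $\int F\,d\nu_r=B+O(1/B)$. For $r\le B^6$ we replace $m_r$ by $M_r$ using \eqref{mass}, and then discard the non-negative terms with $r\ge2$. By (i),
$$5D^2\ge B^2M_1+B\sum_{r>B^6}m_r-O(1).$$
Since $M_1\ge0$, it follows that $M_1+\sum_{r>B^6}m_r\le O(D^2/B)$. As the $m_r$ sum to $1$, for large $B$ we obtain
\begin{equation}\label{half}
\sum_{2\le q\le B^6}M_q\ge\frac12.
\end{equation}

\medskip\noindent\emph{Step 3: an upper bound from the discrepancy.}
Let
$$W(\alpha):=\frac1Q\sum_{n=1}^Q\Big|\sum_{j=1}^ne(j\alpha)\Big|^2,$$
so that $\int W\,d\sigma\le5D^2$ by (i). For $2\le q\le Q$, the inner sum at $\alpha=1/q$ has magnitude at least $\frac q\pi|\sin(\pi n/q)|$. Thus $W(1/q)\gg q^2$. Also, $W$ has Lipschitz constant $O(Q^3)$.

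The points $1/q$ with $2\le q\le Q$ are $Q^{-2}$-separated, so any $\alpha$ is within $Q^{-4}$ of at most one of them. For that $q$ we have $q^2K_q(\alpha)\le q^2\ll W(\alpha)+1$. For all other $q$ we have $K_q(\alpha)\le(Q^4/L)^2$. Hence $\sum_{2\le q\le Q}q^2K_q\ll W+1$ pointwise. Integrating gives
\begin{equation}\label{moment}
\sum_{2\le q\le Q}qM_q\ll D^2.
\end{equation}

\medskip\noindent\emph{Step 4: summing along chains.}
For a squarefree $s$ with $2\le s\le B^6$, let $\mathcal Q_s$ be the set of natural numbers having exactly the same prime factors as $s$. Put
$$u_s:=\max\{qM_q:q\in\mathcal Q_s,\ q\le B^6\}.$$
Since $\sum_{q\in\mathcal Q_s}1/q=1/\varphi(s)$, the bound \eqref{half} implies
$$\sum_s\frac{u_s}{\varphi(s)}\ge\frac12.$$
Let $q$ attain the maximum defining $u_s$, and choose a prime $p|s$. The numbers $qp^k$ with $0\le k\le6\log B/\log p$ lie in $\mathcal Q_s$ and are at most $Q$. There are at least $6\log B/\varphi(s)$ of them, because $\log p\le p-1\le\varphi(s)$. By \eqref{chain}, each contributes at least $u_s-O(B^{-24})$ to the sum in \eqref{moment}. The sets $\mathcal Q_s$ are disjoint, so
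$$\sum_{2\le q\le Q}qM_q\ge6\log B\sum_s\frac{u_s}{\varphi(s)}-O(1)\ge3\log B-O(1).$$
Comparing this with \eqref{moment} gives $D^2\gg\log B$. This proves Proposition \ref{growth}, and with it Theorem \ref{main}.

\section{Multiplicative functions with small sums}\label{small-sec}

In both constructions we start from the function $\psi$ of Example \ref{bcc}. We alter its values at large primes so as to cancel the last sum in \eqref{layers}, which leaves only $k$ bounded terms. Steering partial sums by means of new primes was tried experimentally in {\tt Polymath5} \cite{polymath}. The difficulty is that a change at $p$ also affects every multiple of $p$. We handle small multiples by M\"obius inversion, and we correct for large multiples at a later scale.

\subsection{Unit vectors}

We prove Theorem \ref{upper}. We may assume that $N$ is large. Put
$$G:=G(N),\qquad M:=\exp\big(\sqrt{\log N\log G}\big),$$
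so that $\log N\le G\le M\le N$. Let $Q=5^k$ be the least power of $5$ that is at least $M^{10}$. Let $\chi$ be the character modulo $5$ with $\chi(2)=i$.

\begin{proposition}\label{steer}
For every $|z|=1$ there is a completely multiplicative function $g_z$ of magnitude $1$ such that
$$\sum_{m\le x}g_z(m)=\sum_{0\le j<k}z^jS_\chi(x/5^j)+O(1)\qquad(x\le N).$$
\end{proposition}

Assuming this, define $f(n):=k^{-1/2}(g_z(n))_{z^k=1}$, a unit vector in $\C^k$. For $n\le N$ and any $d$, complete multiplicativity and orthogonality give
$$\Big\|\sum_{j=1}^nf(jd)\Big\|^2=\frac1k\sum_{z^k=1}\Big|\sum_{j=1}^ng_z(j)\Big|^2\ll k\ll\sqrt{\log N\log G}.$$
This is Theorem \ref{upper}.

\begin{proof}[Proof of Proposition \ref{steer}]
Let $\psi$ be as in Example \ref{bcc}. We look for $g=g_z$ with $g(p)=\psi(p)+\beta(p)$, where $\beta(p)=0$ for $p\le M$. Define $E(m):=0$ if $m=np$ with $n\le M<p$, and $E(m):=g(m)-\psi(m)$ otherwise. Then
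\begin{equation}\label{split}
\sum_{m\le x}g(m)=\sum_{m\le x}\psi(m)+\sum_{n\le M}\psi(n)\sum_{p\le x/n}\beta(p)+\sum_{m\le x}E(m).
\end{equation}
The value $E(m)$ depends only on the $\beta(p)$ with $p<m/M$. For $m\le2N$, telescoping the product gives
\begin{equation}\label{rem}
E(m)\ll\log N\max_{p<m/M}|\beta(p)|.
\end{equation}
With the convention $\psi(0)=E(0)=0$, put
$$U(x):=z^k\int_0^{x/Q}\psi(\lfloor t\rfloor)\,dt+\int_0^xE(\lfloor t\rfloor)\,dt.$$
Then
\begin{equation}\label{target}
U(x)=\sum_{m\le x:\ Q|m}\psi(m)+\sum_{m\le x}E(m)+O(1).
\end{equation}

We shall construct $\beta$ together with a Lipschitz function $v$ on $[0,2N]$ that vanishes on $[0,Q]$. Given $v$, set
$$b(x):=\sum_{n\le M}\mu(n)\psi(n)v(x/n).$$
By M\"obius inversion,
\begin{equation}\label{invert}
\sum_{n\le M}\psi(n)b(x/n)=v(x)+\sum_{M<m\le M^2}\gamma(m)v(x/m),
\end{equation}
with coefficients $\gamma(m)$, independent of $v$, that satisfy $\sum_m|\gamma(m)|/m\le(1+\log M)^2$. We impose two rules.

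\begin{itemize}
\item[(a)] In each interval $(lG,(l+1)G]$ with $0\le lG\le N$, choose primes $p=1\ (5)$ and $p'=2\ (5)$. Choose $g(p)$ and $g(p')$ on the unit circle so that
$$\beta(p)+\beta(p')=\zeta:=b((l+1)G)-b(lG),\qquad|\beta(p)|+|\beta(p')|\ll|\zeta|.$$
Leave all other primes unchanged. This is possible when $\zeta$ is small, by the inverse function theorem applied to $(s,t)\mapsto e^{is}+ie^{it}$ at the origin.
\item[(b)] The right side of \eqref{invert} equals $-U(x)$.
\end{itemize}

These rules determine $v$ recursively. Put $y_j:=\min(2N,Q(M/2)^j)$. On $[0,y_0]$ we take $v=0$. Then $\beta(p)=0$ for $p\le Q-G$, so $U=0$ on $[0,y_0]$ and (b) holds there.

Now suppose that $y_j<2N$ and that $v$ has been defined on $[0,y_j]$, with Lipschitz constant $A_j\le M^{-5}$. Then $b$ has Lipschitz constant $O(A_j\log M)$ on this interval. Rule (a) defines $\beta(p)=O(A_jG\log M)=O(M^{-3})$ for all $p\le y_j-G$. Since $y_{j+1}/M\le y_j-G$, this determines $U$ on $[0,y_{j+1}]$. Rule (b) then extends $v$ to $[0,y_{j+1}]$. By \eqref{rem}, the Lipschitz constant of the extension satisfies
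$$A_{j+1}\le\frac1Q+O(A_jG\log M\log N)+A_j(1+\log M)^2\le\frac1Q+G^4A_j.$$
We have $A_0=0$, and at most $1+\log N/\log(M/2)$ steps are needed. Hence at every step
$$A_j\le\frac2Q\,G^{4\log N/\log(M/2)}\le\frac{M^5}Q\le M^{-5},$$
and the recursion runs to completion.

Rule (a) gives $\sum_{p\le y}\beta(p)=b(y)+O(M^{-3})$ for $y\le N$. By \eqref{invert} and (b), the middle term on the right of \eqref{split} is therefore $-U(x)+O(1)$. The proposition now follows from \eqref{target} and \eqref{layers}.
\end{proof}

\begin{remark}
We took $Q$ so large because \eqref{rem} ignores all cancellation among the $E(m)$. If that cancellation could be exploited, one might hope to take $Q$ to be a power of $\log N$, which would match Theorem \ref{main}. This is only speculation.
\end{remark}

\subsection{Signs}

We prove Theorem \ref{signs}. Values at primes can now only be flipped, so we use a random procedure. We need the following standard tail bound. Suppose that $E_1,E_2,\dots$ are events adapted to a filtration $(\mathcal F_i)$, and that $\sum_i\P(E_i\mid\mathcal F_{i-1})\le\kappa$ almost surely. Then for $t\ge\kappa$,
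\begin{equation}\label{tail}
\P(\text{at least $t$ of the $E_i$ occur})\le(e\kappa/t)^t.
\end{equation}
Indeed, the number $\mathbf Z$ of events that occur satisfies $\E u^{\mathbf Z}\le e^{(u-1)\kappa}$ for $u\ge1$, and one takes $u=t/\kappa$.

Fix $0<\delta<(1-\theta)/10$. Let $w$ be an integer that is large in terms of $\delta$, let $P$ be the product of the primes up to $w$, and let $N$ be large in terms of all of these. Put
$$M:=N^\delta,\qquad Y:=N^{\theta+\delta},\qquad A:=\delta\log N,\qquad\lambda(x):=N^{\theta+4\delta}x^{-\delta}.$$
Let $Q=3^k$ be the least power of $3$ exceeding $N^{\theta+5\delta}$. Partition $[Q,\infty)$ into consecutive \emph{windows} of the form $[x,x+\lambda(x))$. Each window has length less than $Q$. Since $\theta$ is admissible, every interval $(x,x+Y]$ with $Q\le x\le2PN$ contains at least $YN^{-o(1)}$ primes from each class $\pm1\ (3)$.

Let $\psi$ be the function of Example \ref{bcc} with $q=3$ and $z=-1$. We obtain $g$ from $\psi$ by reversing the sign at certain primes, which we call \emph{flipped}.

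\medskip\noindent\emph{The procedure.}
A \emph{request} is a pair $(y,s)$ with location $y\in[Q,N]$ and sign $s=\pm1$. It records an unwanted jump of $2s$ at $y$ in the partial sums. Requests are served in increasing order of location. We abort if serving a request would make the number served from its window exceed $A$.

To serve $(y,s)$, choose a \emph{base point} $\bxi$ uniformly from the window following that of $y$. Then, for each $l|P$, flip a prime $\p_l$ chosen uniformly from the unflipped primes satisfying
$$l\bxi<\p_l\le l\bxi+Y,\qquad\chi(\p_l)=s\mu(l)\psi(l).$$
Each window holds at most $A$ base points. So only $O_w(A)$ primes in this interval have been flipped already, and at least $YN^{-o(1)}$ choices remain. We call $n\p_l$ a \emph{short multiple} if $nl\le M$.

Requests are of three types. Those with location beyond $N$ are ignored.
\begin{itemize}
\item[1.] Each jump of the function $x\mapsto2\lfloor\frac12\sum_{m\le x,\,Q|m}\psi(m)\rfloor$ gives a request.
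\item[2.] Serving $(y,s)$ creates the requests $(r\bxi,-s\psi(r))$ for $1<r\le M$ with $(r,P)=1$.
\item[3.] Each $m$ with $g(m)\ne\psi(m)$ that is not a short multiple gives the request $(m,g(m))$.
\end{itemize}
Serving a request flips only primes beyond its location. Thus $g(m)$ is known by the time the procedure reaches $m$, and the procedure is well defined.

\medskip\noindent\emph{The partial sums.}
Suppose that the procedure does not abort. All flipped primes exceed $M$, so a short multiple $n\p_l$ has only one flipped prime factor. Writing $r=nl$, we therefore have
$$g(n\p_l)-\psi(n\p_l)=-2s\mu(l)\psi(r),\qquad r\bxi<n\p_l\le r(\bxi+Y).$$
Fix $r\le M$ and sum over $l|(r,P)$. Provided that $x\notin[r\bxi,r(\bxi+Y)]$, the total contribution of these short multiples to $\sum_{m\le x}(g(m)-\psi(m))$ is
$$-2s\,\psi(r)\,1_{(r,P)=1}\,1_{r\bxi\le x}.$$
For $r=1$ this cancels the request being served. For $r>1$ it is the jump recorded by a request of type 2.

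For a given $\bxi$, the intervals $[r\bxi,r(\bxi+Y)]$ with $r\le M$ are disjoint, because $MY<Q$. Let $\mathbf Z(x)$ be the number of served requests for which $x$ lies in one of these intervals. Using \eqref{layers}, we find for $x\le N$ that
$$\sum_{m\le x}g(m)=\sum_{0\le j<k}(-1)^jS_\chi(x/3^j)+2\sum_{(y,s):\ y\le x<\bxi}s+O_w(1+\mathbf Z(x)).$$
The first sum has magnitude at most $(k+1)/2$, since $S_\chi$ takes only the values $0$ and $1$. The second involves requests from at most two windows. Hence
\begin{equation}\label{final}
\Big|\sum_{m\le x}g(m)\Big|\le\frac k2+4A+O_w(1+\mathbf Z(x)).
\end{equation}

\medskip\noindent\emph{The probability estimates.}
In the sums below, each probability is conditioned on everything that happened before the request in question was served. The function $\lambda$ is decreasing, and at most $A$ requests are served from each window. So, whether or not the procedure aborts, every Borel set $\mathcal E$ satisfies
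\begin{equation}\label{intensity}
\sum_{\text{served requests}}\P(\bxi\in\mathcal E\mid\text{past})\le A\int_{\mathcal E}\frac{du}{\lambda(u)}.
\end{equation}
A given prime $p$ can be chosen as $\p_l$ only if $l\bxi\in[p-Y,p)$, and it is then chosen with probability at most $N^{o(1)}/Y$. Consequently
\begin{equation}\label{prime}
\sum_{\text{served requests}}\P(\text{$p$ is flipped for this request}\mid\text{past})\le\frac{N^{o(1)}}{\lambda(p)}.
\end{equation}

Fix a window $I=[x,x+\lambda(x))$ with $x\le N$. It contains at most one request of type 1.

Each served request creates at most one request of type 2 in $I$, and any multiplier $r$ that occurs exceeds $w$. By \eqref{intensity}, the conditional probabilities of doing so sum to at most
$$A\sum_{r>w}\frac{\lambda(x)/r}{\lambda(2x/r)}\le\frac{2Aw^{-\delta}}\delta.$$
If $w$ is large enough in terms of $\delta$, then \eqref{tail} shows that $I$ receives fewer than $A/2$ requests of type 2, except with probability at most $N^{-3}$.

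A request of type 3 located at $m\in I$ requires a flipped prime $p|m$ with $p<Pm/M$. A single served request can supply such a prime for at most $\tau(P)$ values of $m\in I$, since flipped primes exceed the length of $I$. By \eqref{prime}, the conditional probabilities of supplying one sum to at most
$$\sum_{m\in I}\ \sum_{p|m:\ p<Pm/M}\frac{N^{o(1)}}{\lambda(p)}\le N^{o(1)}M^{-\delta}=N^{-\delta^2+o(1)}.$$
By \eqref{tail}, the window $I$ receives $O_{\delta,w}(1)$ requests of type 3, except with probability at most $N^{-3}$.

Finally, fix an integer $x\le N$. A request is counted by $\mathbf Z(x)$ only if $\bxi\in\bigcup_{r\le M}[x/r-Y,x/r]$. By \eqref{intensity}, the conditional probabilities of this sum to $O(AMY/\lambda(N))=N^{-\delta+o(1)}$. So $\mathbf Z(x)=O_\delta(1)$, except with probability at most $N^{-3}$.

We take a union bound over the windows and over $x$. With positive probability, no window receives more than $A$ requests, so that the procedure does not abort, and $\mathbf Z(x)=O_\delta(1)$ for all integers $x\le N$. For such an outcome, \eqref{final} gives
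$$\max_{x\le N}\Big|\sum_{m\le x}g(m)\Big|\le\frac{(\theta+5\delta)\log N}{2\log3}+4\delta\log N+O_{\delta,w}(1).$$
Since $\delta$ can be arbitrarily small, Theorem \ref{signs} follows.

\subsection{Infinite sequences}

It remains to prove Corollary \ref{fail}. Put $N_j:=2^{2^j}$. Let $f_j$ be a sequence of signs, or of unit vectors in $\ell^2$, whose discrepancy up to $N_j$ is as small as Theorem \ref{signs} or Theorem \ref{upper} provides. If $G(N)=N^{o(1)}$, then every $\theta$ is admissible, so in the case of signs we may arrange that $\disc_{N_j}(f_j)=o(\log N_j)$.

Define $f:=f_j$ on $(N_{j-1},N_j]$ for $j\ge1$, and let $f(1),f(2)$ be arbitrary signs or unit vectors. The part of a homogeneous progression lying in $(N_{j-1},N_j]$ is the difference of two homogeneous progressions in $[1,N_j]$. Hence
$$\disc_N(f)\le2+2\sum_{i=1}^j\disc_{N_i}(f_i)\qquad(N_{j-1}<N\le N_j).$$
Since $\log N_i$ grows geometrically and $\log N_j\le2\log N$, all three assertions follow by summation.

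\end{document}
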